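\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\def\IF{\mathbb F}
\def\IZ{\mathbb Z}
\def\IC{\mathbb C}
\def\CA{\mathcal A}
\def\CW{\mathcal W}
\def\bx{\mathbf x}
\def\la{\langle}
\def\ra{\rangle}
\def\La{\Lambda}
\def\tr{\operatorname{tr}}
\def\Spec{\operatorname{Spec}}

\begin{document}

\title{A Classification of Fracton Stabilizer Codes\\ up to Gapped Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify periodic Pauli stabilizer codes of prime-dimensional qudits in three spatial dimensions, fracton codes included, up to gapped interfaces along a lattice plane. An interface is any periodic commuting-projector Hamiltonian with local topological order; its terms need not be Pauli operators. The classes form a direct limit of Witt groups, which we compute with the localization sequence of $L$-theory. The answer is an infinite direct sum indexed by inversion-symmetric algebraic curves. In particular, for every prime, including qubits, there are stabilizer codes whose boundary cannot be gapped by periodic commuting projectors. This never happens in two dimensions. We also give a cubic code that has no such boundary along any lattice plane.
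\end{abstract}

\section{Introduction}

Can the boundary of a commuting Hamiltonian always be gapped by commuting terms? For translation-invariant Pauli codes the answer is yes in two dimensions \cite{H21,RY25}, and for invertible codes of prime-dimensional qudits in three \cite{H22}. Boundaries are also known for the standard fracton models \cite{BI,ABDDW}. Here we answer the question for all periodic three-dimensional codes of qudits of prime dimension $p$, and the answer is no. More precisely, fix a lattice plane and identify two codes if a periodic commuting-projector interface along that plane joins them. We prove that the classes form the group
\begin{align}\label{eq:main}
\CW\cong\begin{cases}
\bigoplus_{D}W(\IF_p(D))\,,& p\ \text{odd}\,,\\[1mm]
\bigoplus_{D}I(\IF_p(D))\,,& p=2\,.
\end{cases}
\end{align}
The sum runs over the inversion-symmetric irreducible curves $D$ in the two-dimensional algebraic torus on which no nontrivial monomial is constant, taken up to coarse-graining. The group $W(\IF_p(D))$ is the hermitian Witt group of the function field of $D$, and $I$ is its subgroup of even rank. Each summand is infinite. A code has a gapped boundary if and only if its class vanishes, and then the boundary can be chosen to be a stabilizer Hamiltonian.

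Our starting point is the method of Geiko and Shuklin \cite{GS}. They treat an invertible code as a formation, and they compute its class modulo condensation from the localization sequence and the Laurent splitting of $L$-theory. Their localization inverts the nonzero integers. We invert the nonzero polynomials in the translations along the plane. After this localization every code, fracton or not, is an invertible code on a line, and its boundary is a nonsingular form. The excitations reappear as linking forms supported on curves. That this algebra also obstructs \emph{non-Pauli} boundaries requires a separate argument. We show that the charges condensed at an arbitrary commuting-projector boundary form a lagrangian in these linking forms.

The closest earlier results are the following. Ruba and Yang \cite{RY25} introduced boundary operator modules and their Witt equivalence in every dimension, following \cite{HFH,STVY}, and settled the two-dimensional case. Our boundary module is theirs. Yang and Yu \cite{YY} classified \emph{fully mobile} codes up to an algebraic notion of gapped interface. Algebraic frameworks for fracton excitations were developed in \cite{RY26,SWYBH}. We are not aware of an earlier classification up to interfaces that includes fractons, or of an earlier stabilizer code shown to have no periodic commuting-projector boundary. The principle that a gapped boundary condenses a lagrangian comes from the theory of abelian anyons \cite{KS,L13}. Our proof of it for fractons adapts the alternative between order and disorder parameters of \cite{L20}, and counting at the corners of overlapping regions as in \cite{BPT}.

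\subsection*{Organization of the paper}
Forms, residues and coarse-graining are reviewed in \S\ref{sec:forms}. In \S\ref{sec:codes} we define gapped boundaries and the invariant, and construct a boundary whenever the invariant vanishes. The analysis of general commuting-projector boundaries occupies \S\ref{sec:condensed}. We compute $\CW$ and complete the classification in \S\ref{sec:L}. Explicit codes without gapped boundaries are given in \S\ref{sec:examples}.

\section{Forms over Laurent rings}\label{sec:forms}

Put $A=\IF_p[x^{\pm1},y^{\pm1}]$ and $R=A[z^{\pm1}]$, with the involution that inverts the variables. Let $K$ be the fraction field of $A$. We write $\bx^j$ for the monomial of $A$ with exponent $j\in\IZ^2$, and $\tr$ for the constant term of a Laurent polynomial. A \emph{box} is a product of integer intervals, and $X^{+r}$ is the $r$-neighborhood of $X$ in the maximum norm.

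\begin{lemma}\label{lem:local}
Every submodule $N$ of $\IF_p[\IZ^d]^\nu$ has a finite generating set with the following property. Each element of $N$ supported in a box is an $\IF_p$-combination of translates of generators supported in the same box.
\end{lemma}
\begin{proof}
Homogenize each variable separately. The elements of $N$ supported in $\prod_i[0,n_i]$ become the component of degree $(n_1,\dots,n_d)$ of a graded submodule of $\IF_p[s_1,t_1,\dots,s_d,t_d]^\nu$. This submodule has finitely many homogeneous generators.
\end{proof}

\subsection{Lattices and coarse-graining}
Forms are anti-hermitian and conjugate-linear in the first argument. For a field $E$ with a nontrivial involution, $W(E)$ is the Witt group of nondegenerate forms. Such forms are diagonalizable, and a form has class zero exactly when it has a lagrangian, that is, a subspace $U=U^\perp$. Rescaling identifies them with hermitian forms. These facts hold in characteristic two as well; see \cite{Sch} for background.

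A \emph{lattice} in a form over $K$ is a finitely generated $A$-submodule $B$ that spans it. The dual lattice is
\[
B^{\#}=\{c:\la c,B\ra\subset A\}\,,
\]
and $B$ is \emph{integral} if $B\subset B^\#$. Since $A$ is regular of dimension two, $B^{\#}$ is projective and $B^{\#\#}/B$ is finite. Finitely generated projective $A$-modules are free \cite{Swan}. Whenever $\la u,v\ra$ is a polynomial we put $[u,v]=\tr\la u,v\ra$, so that
\begin{align}\label{eq:recover}
\la u,v\ra=\sum_j[\bx^ju,v]\,\bx^j\,.
\end{align}

Let $A_m=\IF_p[x^{\pm m},y^{\pm m}]$, with fraction field $K_m$. Discarding the monomials outside $A_m$ extends to a $K_m$-linear map $\tr_m:K\to K_m$. Composing forms with $\tr_m$ is \emph{coarse-graining}. It changes neither dual lattices nor the pairing $[\cdot,\cdot]$. We order the integers $m$ by divisibility and define
\begin{align}\label{eq:W}
\CW=\varinjlim_m W(K_m)\,.
\end{align}

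\subsection{Curves and residues}
A \emph{curve} is an irreducible closed subset $D\subset\Spec A_m$ of dimension one. It is \emph{symmetric} if the involution preserves it. The involution has finitely many fixed points, so it then acts nontrivially on the function field $\IF_p(D)$. A curve is \emph{toric} if some nontrivial monomial restricts to a root of unity on it. Coarse-graining sends toric curves to toric curves and non-toric curves to non-toric ones.

\begin{lemma}\label{lem:global}
Let $D$ be symmetric, let $E=\IF_p(D)$, and let $F$ be the fixed field of the involution.
\begin{enumerate}
\item[(a)] The subgroup $I(E)\subset W(E)$ of even rank has index two. The signed discriminant identifies it with the infinite group $F^\times/\{g\bar g:g\in E^\times\}$.
\item[(b)] Let $E'\subset E$ be a subfield of finite index on which the involution restricts to a nontrivial involution, with fixed field $F'$. Let $s:E\to E'$ be nonzero, $E'$-linear and compatible with the involutions. The transfer $s_*$ multiplies ranks by $[E:E']$ and acts on $I(E)$ by the norm $N_{F/F'}$.
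\end{enumerate}
\end{lemma}
\begin{proof}
(a) A hermitian form of rank at least three gives a quadratic form in at least six variables over $F$. This is isotropic, because $F$ is a $C_2$ field \cite{Lang}. A form of rank two realizes any discriminant, and is hyperbolic when the signed discriminant is trivial. Finally, infinitely many places of $F$ are inert in $E$, and $g\bar g$ has even valuation at each of them.

(b) Use a basis of $F$ over $F'$. The Gram matrix of $s_*\la a\ra$ is that of $s_*\la1\ra$ times the matrix of multiplication by $a$. The differences $\la a\ra-\la b\ra$ generate $I(E)$.
\end{proof}

For an integral lattice $B$, the module $B^\#/B$ carries a pairing with values in $K/A$. Localizing at a symmetric curve $D$ gives a nonsingular linking form over a discrete valuation ring. Its Witt class depends only on the class of $B\otimes K$ \cite[Ch.~3]{R81}. By d\'evissage we may assume that the maximal ideal annihilates the module, and we obtain the \emph{residue}
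\[
\partial_D:W(K)\longrightarrow W(\IF_p(D))\,.
\]
It is defined up to a fixed rescaling. Its rank has the parity of the valuation of a Gram determinant along $D$.

Coarse-graining leaves $B^\#/B$ unchanged and composes its pairing with $\tr_m$. Hence, for a symmetric curve $D'\subset\Spec A_m$,
\begin{align}\label{eq:transfer}
\partial_{D'}\circ\tr_m=\sum_{D\mapsto D'}(s_D)_*\circ\partial_D\,,
\end{align}
where $D$ runs over the symmetric curves above $D'$ and each $s_D$ is as in Lemma \ref{lem:global}(b). The other curves above $D'$ come in conjugate pairs and contribute hyperbolic forms.

\section{Stabilizer codes and their boundaries}\label{sec:codes}

\subsection{Gapped boundaries}
Place $q$ qudits of dimension $p$ on each site of $\IZ^3$. As in \cite{H13}, Pauli operators $u_v$ are labeled up to phase by $v\in P=R^{2q}$. The form on $P$ is $\la(a,b),(a',b')\ra=a^\dagger b'-b^\dagger a'$, and
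\[
u_vu_{v'}=\omega^{[v,v']}u_{v'}u_v
\]
for a primitive $p$-th root of unity $\omega$.

\begin{definition}
A \emph{code} is a submodule $L\subset P$ with $L^\perp=L$, together with a consistent periodic choice of eigenvalues for its operators. Its Hamiltonian consists of the projectors onto these eigenvalues, for the translates of a finite generating set. A \emph{periodic code} is one that takes this form after sites are grouped into cubes of some side $m$.
\end{definition}

We make no assumption on the mobility of excitations. Given a lattice plane, we choose a basis of $\IZ^3$ in which it is the plane $z=0$.

\begin{definition}\label{def:boundary}
Keep the qudits with $z\geqslant0$, and add ancillas of any finite dimension on the plane. A \emph{gapped boundary} of $L$ is a family of commuting projectors $h_\gamma$ of bounded range, finitely many per site, such that:
\begin{enumerate}
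\item[(i)] the ancillas and the family are periodic along the plane, with some period;
\item[(ii)] outside a slab of finite thickness, the family consists of the terms of the Hamiltonian of $L$;
\item[(iii)] there is an $r$ such that, for every cube $X$ and every operator $a$ supported in $X$,
\begin{align}\label{eq:LTO}
\Pi_{X^{+r}}\neq0\,,\qquad \Pi_{X^{+r}}\,a\,\Pi_{X^{+r}}\in\IC\,\Pi_{X^{+r}}\,.
\end{align}
\end{enumerate}
Here $\Pi_Y$ is the product of the $h_\gamma$ supported in $Y$. The boundary is \emph{Pauli} if each $h_\gamma$ is a spectral projector of a Pauli operator. A \emph{gapped interface} between $L_1$ and $L_2$ is a gapped boundary of $L_1\oplus L_2^{\rm ref}$, where $L_2^{\rm ref}$ is the reflection of $L_2$ in the plane.
\end{definition}

Condition (iii) is local topological order in the sense of \cite{BHM}. It excludes local degeneracy and allows the boundary to carry anyons of its own.

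\subsection{The boundary form}
Let $P_+$ be the labels supported in $z\geqslant0$, and put $L_+=L\cap P_+$. Let $M\subset P_+$ be the labels commuting with $L_+$. Formula \eqref{eq:recover} gives an $A$-valued form on the \emph{boundary module}
\[
B=M/L_+\,.
\]

\begin{lemma}\label{lem:B}
The module $B$ is an integral lattice in a nondegenerate form over $K$.
\end{lemma}
\begin{proof}
Choose generators of $L$ as in Lemma \ref{lem:local}. Their translates that straddle the plane form finitely many $\IZ^2$-orbits. Pairing with them is an $A$-linear map from $M$ to a free module of finite rank, with kernel $P_+\cap L^\perp=L_+$. So $B$ is finitely generated and torsion-free.

The truncation to $z\geqslant0$ of any element of $L$ lies in $M$. A vector in $M$ orthogonal to $M$ is therefore orthogonal to $L$, and lies in $L_+$.
\end{proof}

\begin{definition}
The \emph{boundary class} $\beta(L)\in\CW$ is the class of $B\otimes K$. For a code of period $m$ we use $A_m$ and $K_m$.
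\end{definition}

The space $B$ and the pairing $[\cdot,\cdot]$ do not depend on the grouping of sites, so $\beta$ is well defined. It is additive under stacking. If $L_-$ and $B_-$ are the analogues of $L_+$ and $B$ for $z<0$, then $L/(L_+\oplus L_-)$ is a lagrangian in $B\oplus B_-$. Hence
\begin{align}\label{eq:reflection}
\beta(L^{\rm ref})=-\beta(L)\,.
\end{align}

\begin{proposition}\label{prop:pauli}
If $\beta(L)=0$, then $L$ has a Pauli gapped boundary.
\end{proposition}
\begin{proof}
After coarse-graining, $B\otimes K$ has a lagrangian $U$. Then $N=U\cap B$ equals its orthogonal complement in $B$, and so does its preimage $L'$ in $P_+$.

We first choose eigenvalues. Take the Pauli operators with labels in $L'$ and phases in the group $\mu$ of $2p$-th roots of unity, and identify those in $L_+$ with their eigenvalues. The result is an abelian group containing $\mu$, finitely generated as a $\IZ[\IZ^2]$-module. Such modules are residually finite \cite{Hall}, so $\mu$ injects into a finite quotient module. A character of this quotient extending the identity of $\mu$ gives consistent periodic eigenvalues.

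Apply Lemma \ref{lem:local} to $L$, and to $N$ in the embedding of Lemma \ref{lem:B}. As terms, take the projectors of the generators of $L$ lying in the half-space, and of lifts of the generators of $N$. Replacing the generators of $L$ by another finite generating set far from the plane only changes the constants below.

It suffices to check \eqref{eq:LTO} for a Pauli operator $u_v$ supported in $X$. If $v\notin L'$, then $u_v$ fails to commute with a generator that overlaps it, and the compression is zero. Suppose $v\in L'$. Its image in $N$ is supported near $X$, and is zero unless $X$ is near the plane. Subtracting nearby lifts leaves an element of $L_+$ supported in a bounded neighborhood of $X$. By Lemma \ref{lem:local}, $v$ is a sum of generators near $X$, so $u_v$ acts as a scalar on $\Pi_{X^{+r}}$.
\end{proof}

\subsection{Codes with one generator}
\begin{lemma}\label{lem:bezout}
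Let $f,g\in R$ be nonzero and coprime, with $\bar fg=\bar gf$. Write $\sigma=(f,g)=\sum_{i=0}^{\ell}\sigma_iz^i$ with $\sigma_0,\sigma_\ell\neq0$. Then $L=R\sigma$ satisfies $L^\perp=L$, and $B\otimes K$ has rank $\ell$. In a suitable basis its Gram determinant is a unit of $A$ times the resultant of $f$ and $g$, viewed as polynomials of formal degree $\ell$ in $z$.
\end{lemma}
\begin{proof}
Coprimality gives $\bar\sigma=u\sigma$ for a unit $u$. So $(a,b)\perp\sigma$ means $fb=ga$, and $L^\perp=L$. Comparing coefficients gives $\bar\sigma_i=u'\sigma_{\ell-i}$ for a unit $u'\in A$.

The proof of Lemma \ref{lem:B} shows that the rank is at most $\ell$. The truncations $t_i=\sum_{n\geqslant0}\sigma_{i+n}z^n$, $1\leqslant i\leqslant\ell$, have Gram matrix
\[
\la t_i,t_{i'}\ra=u'\sum_{n\geqslant0}\big(f_{\ell-i-n}\,g_{i'+n}-g_{\ell-i-n}\,f_{i'+n}\big)\,.
\]
Up to a unit and the order of the rows, this is the B\'ezout matrix of $f$ and $g$. Its determinant is the resultant up to sign \cite[Ch.~12]{GKZ}, and the resultant is nonzero.
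\end{proof}

Periodic eigenvalues exist for these modules, since $R\sigma$ is free.

\begin{example}\label{ex:realize}
Let $\psi\in A$ with $\psi\neq\bar\psi$, and let $L_\psi$ be generated by
\[
\sigma=(1-z,\ \psi-z\bar\psi)\,.
\]
Here $\ell=1$ and $t_1=(-1,-\bar\psi)$, so the boundary form is $\la\bar\psi-\psi\ra$. Every form of rank one arises in this way. Indeed, after multiplying by a norm its entry is a polynomial $\phi=-\bar\phi$. For odd $p$ take $\psi=-\phi/2$. For $p=2$ take $\psi=x\phi$, which changes $\phi$ by the norm $(1+x)(1+\bar x)$. Stacking, we see that \emph{every element of $\CW$ is the class of a periodic code}.
\end{example}

\section{Condensed charges at a commuting-projector boundary}\label{sec:condensed}

In this section $L$ has a gapped boundary, not necessarily Pauli. We group sites so that the period is one. All constants are independent of the regions considered.

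\subsection{The algebra of boundary operators}
Choose $z_0$ so large that two conditions hold. First, every term other than a bulk term is supported in $z<z_0$. Second, every element of $L$ supported in $z\geqslant z_0$ is a sum of generators whose terms belong to the family; this is possible by Lemma \ref{lem:local}. The stabilizers in $z\geqslant z_0$ then commute with all $h_\gamma$.

Take the local operators that commute with these stabilizers, and set each stabilizer equal to its eigenvalue. Count the qudits below $z_0$ among the ancillas. The quotient algebra $\CA$ has a basis of \emph{Weyl operators}. These are the products of a $u_v$, $v\in B$, with a generalized Pauli operator on the ancillas.

Fix a basis $b_1,\dots,b_\nu$ of $B^\#$. For $X\subset\IZ^2$ put
\begin{align*}
C(X)&=\operatorname{span}_{\IF_p}\{\bx^jb_i:j\in X,\ 1\leqslant i\leqslant\nu\}\,,\\
V(X)&=\{v\in B:\text{every }\la b_i,v\ra\text{ is supported in }X\}\,.
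\end{align*}
Let $\CA(X)$ be the span of the Weyl operators with $v\in V(X)$ and ancilla part in $X$. Each $c\in B^\#$ defines an automorphism, trivial on the ancillas, by
\[
\alpha_c(u_v)=\omega^{[c,v]}u_v\,.
\]
It preserves every $\CA(X)$, and is trivial on $\CA(X)$ when $c\in C(\IZ^2\setminus X)$. For $c\in B$ it is conjugation by $u_c$. We think of $\alpha_c$ as placing the charge $c\in B^\#/B$ at the boundary.

There is a constant $r$ with the following properties.
\begin{enumerate}
\item[(A1)] $V(X)\subset C(X^{+r})$. Hence $\CA(X)$ and $\CA(X')$ commute when $X^{+r}\cap X'=\emptyset$.
\item[(A2)] The images of the terms, again denoted $h_\gamma$, are commuting projectors. Each lies in $\CA(X_\gamma)$ for a set $X_\gamma$ of diameter at most $r$, and those different from $1$ form finitely many orbits.
\item[(A3)] Equation \eqref{eq:LTO} holds for squares $X\subset\IZ^2$ and $a\in\CA(X)$, with $\Pi_Y$ the product of the $h_\gamma$ with $X_\gamma\subset Y$.
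\end{enumerate}
For (A1), expand $v$ in the basis dual to the $b_i$, which lies in $B^{\#\#}\subset B^\#$. For (A3), Lemma \ref{lem:local} applied to $B\subset A^\nu$ lifts $a$ to an operator of bounded depth supported near $X$. We apply \eqref{eq:LTO} to this lift and pass to the quotient. The projectors remain nonzero because a ground state of the half-space exists by compactness and descends to $\CA$.

By (A3) there is exactly one state $\rho$ on $\CA$ with $\rho(h_\gamma)=1$ for all $\gamma$. It is therefore pure and translation invariant. We work in its irreducible GNS representation, with ground vector $\Omega$.

\subsection{Condensed charges}
\begin{definition}
An element $c\in B^\#$ is \emph{condensed} if $\alpha_c$ is implemented by a unitary $T_c$ in this representation. We write $\La$ for the set of condensed elements, and $\La(X)=\La\cap C(X)$.
\end{definition}

The set $\La$ is a translation-invariant subgroup containing $B$. So it is a lattice, and $B\subset\La\subset B^\#$.

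\begin{lemma}\label{lem:absorb}
There is an $r'$ such that $T_c\Omega\in\CA(X^{+r'})\Omega$ for every box $X$ and every $c\in\La(X)$.
\end{lemma}
\begin{proof}
Fix $c\in\La$. Up to a scalar, $T_c\Omega$ is the only vector fixed by all $\alpha_c(h_\gamma)$. Choose a local $a$ with $(T_c\Omega,a\Omega)\neq0$. Let $\Pi'$ be the product of the $\alpha_c(h_\gamma)$ over the finitely many $\gamma$ for which $h_\gamma$ is moved by $\alpha_c$ or fails to commute with $a$. Then $\Pi'a\Omega$ is fixed by all $\alpha_c(h_\gamma)$, and has the same overlap with $T_c\Omega$ as $a\Omega$. Hence $T_c\Omega=a_c\Omega$ for a local $a_c$.

Apply this to the generators of $\La$ from Lemma \ref{lem:local}, and translate. Sums are handled by $T_cT_{c'}\Omega=\alpha_c(a_{c'})a_c\Omega$.
\end{proof}

\begin{lemma}\label{lem:integral}
The lattice $\La$ is integral.
\end{lemma}
\begin{proof}
By irreducibility, $T_cT_{c'}=\omega^{\kappa(c,c')}T_{c'}T_c$ for a translation-invariant bilinear map $\kappa:\La\times\La\to\IF_p$. For $v\in B$ we have $\kappa(c,v)=[c,v]$. If $c$ and $c'$ are far apart, then
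\[
T_{c'}T_c\Omega=a_ca_{c'}\Omega=a_{c'}a_c\Omega=T_cT_{c'}\Omega\,,
\]
so $\kappa(c,c')=0$. Thus $\sum_j\kappa(\bx^jc,c')\bx^j$ is a polynomial. It is $A$-linear in $c'$, and it equals $\la c,c'\ra$ for $c'\in B$. Since $\La/B$ is a torsion module, it equals $\la c,c'\ra$ for all $c'\in\La$.
\end{proof}

The next lemma says that the remaining charges can be measured from a thin ring around them.

\begin{lemma}\label{lem:detect}
There is a $w$ such that, for every square $X$, some projector $e_X\in\CA(X^{+w})$ commutes with $\CA(X)$, fixes $\Omega$, and satisfies
\[
\alpha_c(e_X)=e_X\quad\text{for }c\in\La(X)\,,\qquad
e_X\,\alpha_c(e_X)=0\quad\text{for }c\in C(X)\setminus\La\,.
\]
\end{lemma}
\begin{proof}
Put $X'=X^{+r'}$, $w=r'+3r$ and $\Pi=\Pi_{X^{+w}}$. We first show that
\begin{align}\label{eq:orthogonal}
\Pi\,\CA(X')\,\alpha_c(\Pi)=0\qquad\text{for }c\in C(X)\setminus\La\,.
\end{align}
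Suppose that $\Pi a\,\alpha_c(\Pi)\neq0$ with $a\in\CA(X')$. Let $\Pi_1\geqslant\Pi$ be the product of the $h_\gamma$ for which $X_\gamma$ meets $X'^{+r}$. By (A3), transported by $\alpha_c$,
\[
\alpha_c(\Pi)\,a^\dagger\Pi_1a\,\alpha_c(\Pi)=t\,\alpha_c(\Pi)\quad\text{with }t>0\,.
\]
Put $\rho_c=\rho\circ\alpha_c^{-1}$. Then $b\mapsto t^{-1}\rho_c(a^\dagger\Pi_1b\,\Pi_1a)$ is a state. It takes the value $1$ on the factors of $\Pi_1$. It also takes the value $1$ on the other $h_\gamma$, because they commute with $a$ and are fixed by $\alpha_c$. So this state is $\rho$. The pure states $\rho$ and $\rho_c$ are therefore unitarily equivalent, and $c\in\La$. This proves \eqref{eq:orthogonal}.

Let $e\in\CA(X^{+w})$ be the supremum of the projectors $u\Pi u^\dagger$ over all unitaries $u\in\CA(X')$. It commutes with $\CA(X')$ and fixes $\Omega$. By \eqref{eq:orthogonal}, $e\,\alpha_c(e)=0$ for $c\in C(X)\setminus\La$. For $c\in\La(X)$, Lemma \ref{lem:absorb} gives $T_c^{-1}\Omega\in\CA(X')\Omega$. Hence $eT_c^{-1}\Omega=T_c^{-1}\Omega$, that is, $\alpha_c(e)\Omega=\Omega$. Take $e_X$ to be the infimum of the $\alpha_c(e)$ over $c\in\La(X)$.
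\end{proof}

\begin{lemma}\label{lem:ring}
Let $X$ be a square, let $w'\geqslant w$, and put $Y=X^{+w'}\setminus X$. Suppose that $v\in V(X^{+w'})$ and $[\La(X),v]=0$. Then $\rho(u_v^\dagger bu_v)=\rho(b)$ for every $b$ commuting with $\CA(Y)$.
\end{lemma}
\begin{proof}
The sum
\[
J=\sum_{c\in C(X)/\La(X)}\omega^{[c,v]}\alpha_c(e_X)
\]
is well defined and its projectors are mutually orthogonal. So $J\Omega=\Omega$ and $J^\dagger J\Omega=\Omega$.

For $c\in C(X)$ we have $\alpha_c(J)=\omega^{-[c,v]}J$, so $a=u_vJ$ is fixed by $\alpha_c$. Also, $a$ commutes with the ancillas in $X$. Its expansion in Weyl operators therefore shows that $a\in\CA(Y)$. Since $u_v\Omega=a\Omega$ and $a^\dagger a\Omega=\Omega$, the claim follows.
\end{proof}

\subsection{Maximality of the condensate}
\begin{proposition}\label{prop:maximal}
Every element of $\La^\#/\La$ is annihilated by a nonzero polynomial in $y$.
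\end{proposition}
\begin{proof}
Suppose that $c_0\in\La^\#\subset B^\#$, and that $\phi c_0\notin\La$ for every nonzero $\phi\in\IF_p[y^{\pm1}]$. We construct many states that are perfectly distinguishable on one ring, although they all differ from $\rho$ only on a second ring. The two rings cross in a region of bounded size, and this will give a contradiction.

\emph{The states.} Choose $\delta\neq0$ in $A$ with $\delta B^\#\subset B$. After multiplying by a power of $x$, it is a polynomial in $x^{-1}$ with nonzero constant term. Let $n$ be large, and let $\phi$ be any combination of the $y^i$ with $|i|\leqslant n/2$. There are at least $p^n$ such $\phi$.

Expand $\phi/\delta$ in $\IF_p((y))[[x^{-1}]]$. Let $s\in A$ be the part of the expansion supported in the square $\Xi=[-4n,0]\times[-2n,2n]$. Then
\[
s\delta=\phi+\varepsilon\,,
\]
where $\phi$ lies on the right side of $\Xi$, and $\varepsilon$ lies within bounded distance of the other three sides. Put
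\[
v_\phi=s\,(\delta c_0)=\phi c_0+\varepsilon c_0\in B\,,\qquad
\rho_\phi=\rho(u_{v_\phi}^\dagger\,\cdot\,u_{v_\phi})\,.
\]

\emph{The first ring.} Each generator of $\La$ from Lemma \ref{lem:local} has a polynomial pairing with $c_0$. Moreover, $s\delta$ is supported near the boundary of $\Xi$. So if $X_1$ is obtained by shrinking $\Xi$ by a large enough constant, then $[\La(X_1),v_\phi]=0$. Also $v_\phi\in V(X_1^{+w'})$ for some constant $w'\geqslant w$. With $Y=X_1^{+w'}\setminus X_1$, Lemma \ref{lem:ring} gives
\begin{align}\label{eq:agree}
\rho_\phi(b)=\rho(b)\quad\text{for all $b$ commuting with }\CA(Y)\,.
\end{align}

\emph{The second ring.} Let $X_2=[-n,n]^2$, and let $\mathcal N$ be the commutant of $\CA(X_2)$ in $\CA(X_2^{+w})$. For large $n$ we have $\phi c_0\in C(X_2)$, and $\alpha_{\varepsilon c_0}$ is trivial on $\CA(X_2^{+w})$. By Lemma \ref{lem:detect} and the assumption on $c_0$, the projectors
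\[
e_\phi=\alpha_{\phi c_0}(e_{X_2})\in\mathcal N
\]
are mutually orthogonal, and $\rho_\phi(e_\phi)=1$.

\emph{The crossing.} The algebra $\mathcal N$ is spanned by Weyl operators. Hence the Weyl operators of $\CA(Y)$ act on it by conjugation, through a finite group $G$. We claim that $|G|$ is bounded independently of $n$.

The set $Z=Y\cap(X_2^{+w+r}\setminus X_2)$ consists of two rectangles of bounded size. Consider the Weyl operators of $\CA(Y)$ that are trivial on $Z$, and whose label, truncated to $X_2$ in the coordinates $\la b_i,\cdot\ra$, still lies in $B$. Truncation always gives an element of $B^{\#\#}$, and $B^{\#\#}/B$ is finite. So these operators form a subgroup of bounded index. Each of them is the product of an element of $\CA(X_2)$ and an element supported outside $X_2^{+w+r}$, and thus commutes with $\mathcal N$. This proves the claim.

Let $\mathcal E:\mathcal N\to\mathcal N$ be the average over $G$. Its values commute with $\CA(Y)$, and $b\leqslant|G|\,\mathcal E(b)$ for $b\geqslant0$. Using \eqref{eq:agree}, we obtain
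\[
p^n\leqslant\sum_\phi\rho_\phi(e_\phi)
\leqslant|G|\sum_\phi\rho_\phi(\mathcal E(e_\phi))
=|G|\,\rho\Big(\mathcal E\Big(\sum_\phi e_\phi\Big)\Big)\leqslant|G|\,.
\]
This is false for large $n$.
\end{proof}

Put $k=\IF_p(y)$. Lemma \ref{lem:integral} and Proposition \ref{prop:maximal} together say the following.

\begin{proposition}\label{prop:selfdual}
If $L$ has a gapped boundary, then after coarse-graining its boundary form contains a self-dual lattice over $k[x^{\pm1}]$, namely the localization of $\La$.
\end{proposition}

\section{$L$-groups}\label{sec:L}

We use two theorems of Ranicki for the principal ideal domain $O=k[x^{\pm1}]$. Since $k$ contains an element $a$ with $a+\bar a=1$, the quadratic and hermitian theories over $O$ agree, also for $p=2$.

The first is the localization sequence \cite[Ch.~3]{R81}. After d\'evissage it says that
\begin{align}\label{eq:localization}
W(O)\longrightarrow W(K)\xrightarrow{\ (\partial_D)\ }\bigoplus_DW(\IF_p(D))
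\end{align}
is exact. Here $D$ runs over the symmetric curves on which $y$ is not a root of unity.

The second is the Laurent splitting $L_n(k[x^{\pm1}])\cong L_n(k)\oplus L_{n-1}(k)$ \cite{R73}. The odd $L$-groups of a field vanish \cite{R78}, so extension of scalars gives
\begin{align}\label{eq:laurent}
W(k)\cong W(O)\,.
\end{align}

\begin{lemma}\label{lem:die}
\begin{enumerate}
\item[(a)] The image of $W(O)$ in $\CW$ is zero.
\item[(b)] If $D$ is symmetric and toric, every class in $W(\I F_p(D))$ vanishes after some coarse-graining.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:laurent}, the class is extended from a form $h$ over $k$. Coarse-graining by $4$ in the $x$-direction turns it into four copies of $h$. Since $-1$ is a sum of two squares in $\IF_p$, we have $4h=0$.

(b) After coarse-graining, $D$ is a subtorus. Its function field is $\IF_p(t)$, with $\bar t=t^{-1}$, and further coarse-graining is the transfer to $\IF_p(t^m)$. Taking $m=2$ makes the rank even. By Lemma \ref{lem:global}, it remains to follow the discriminant under norms.

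Its zeros and poles other than $0$ and $\infty$ are roots of unity. After a suitable norm they all lie at $t=1$. Being self-conjugate, the discriminant is then $c\,\big((1-t)(1-\bar t)\big)^i$ with $c\in\IF_p^\times$. A further norm with $m=2$ replaces $c$ by $c^2=c\bar c$. The discriminant is now trivial.
\end{proof}

\begin{proposition}\label{prop:residues}
The residues along non-toric symmetric curves induce an isomorphism
\[
\CW\cong\varinjlim_m\ \bigoplus_{D\subset\Spec A_m}W(\IF_p(D))\,.
\]
\end{proposition}
\begin{proof}
The map is defined by \eqref{eq:transfer}. Suppose that all non-toric residues of a class vanish. It has only finitely many toric residues, and they disappear after coarse-graining by Lemma \ref{lem:die}(b). The class then vanishes in $\CW$ by \eqref{eq:localization} and Lemma \ref{lem:die}(a). This proves injectivity.

For surjectivity, let $D$ be symmetric and non-toric. Put $E=\IF_p(D)$, and let $\xi\neq1$ be the image of $x$ in $E$. Choose a nonzero $k$-linear map $s:E\to k$ compatible with the involutions. For $a=\bar a\in E^\times$, consider the form over $O$ on $E[x^{\pm1}]$ given by
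\[
\la u,v\ra=s\Big(\bar u\;a\,\frac{(x-\xi)(1-x^{-1})}{1-\xi}\;v\Big)\,.
\]
The fraction changes sign under the involution, so the form is anti-hermitian. Its linking module is $E[x^{\pm1}]/\big((x-\xi)(1-x^{-1})\big)$. This consists of one copy of $E$ on $D$ and a part on the toric curve $x=1$. So the only non-toric residue has rank one and lies on $D$. Varying $a$ rescales it arbitrarily, and forms of rank one generate $W(E)$.
\end{proof}

To make the limit explicit, identify two non-toric symmetric curves, possibly at different levels $m$, if they have the same image at some common level. Let $\Sigma(D)$ be the set of points of $(\overline{\IF}_p^{\times})^2$ that translate some geometric component of $D$ onto another one, or onto itself. Call $D$ \emph{primitive} if $\Sigma(D)=\{1\}$.

\begin{proposition}\label{prop:explicit}
Every class of non-toric symmetric curves contains a primitive curve $D$. Its summand in Proposition \ref{prop:residues} is $W(\IF_p(D))$ for odd $p$. For $p=2$, the subgroup $I(\IF_p(D))$ maps isomorphically onto the summand.
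\end{proposition}
\begin{proof}
An irreducible curve with an infinite stabilizer is a coset of a subtorus. Hence $\Sigma(D)$ is finite. For $m$ prime to $p$, coarse-graining is the \'etale quotient by the $m$-torsion points. It replaces $\Sigma(D)$ by the set of its $m$-th powers, so a suitable $m$ makes $D$ primitive.

For primitive $D$, each such quotient is birational on $D$ and induces an isomorphism of Witt groups. Coarse-graining by $p$ is the Frobenius map. It gives the extension $E\supset E^p$ of degree $p$, where $E=\IF_p(D)$. Its norm $a\mapsto a^p$ is an isomorphism of fields, so by Lemma \ref{lem:global} the transfer is an isomorphism on $I(E)$. On $W(E)/I(E)$ it is multiplication by $p$. Passing to the limit gives the claim.
\end{proof}

We can now prove the classification.

\begin{theorem}\label{thm:main}
Fix a prime $p$ and a lattice plane in $\IZ^3$. For a periodic code $L$, the following conditions are equivalent:
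\begin{enumerate}
\item[(i)] $L$ has a gapped boundary;
\item[(ii)] $L$ has a Pauli gapped boundary;
\item[(iii)] $\beta(L)=0$.
\end{enumerate}
Two periodic codes have a gapped interface if and only if their boundary classes agree. Every element of $\CW$ is a boundary class, and $\CW$ is given by \eqref{eq:main}.
\end{theorem}
\begin{proof}
Proposition \ref{prop:pauli} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is immediate. Proposition \ref{prop:selfdual} and Lemma \ref{lem:die}(a) give (i)$\Rightarrow$(iii). The statement about interfaces follows from \eqref{eq:reflection}. Surjectivity is Example \ref{ex:realize}. Formula \eqref{eq:main} follows from Propositions \ref{prop:residues} and \ref{prop:explicit}.
\end{proof}

\begin{remark}
For a two-dimensional code the analogue of $K$ is $\IF_p(t)$. The proof of Lemma \ref{lem:die}(b) shows that the corresponding limit is zero, in agreement with \cite{H21,RY25}. The reason is that all roots of a polynomial in one variable are roots of unity, and coarse-graining moves them to $1$. A non-toric curve cannot be removed in this way.
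\end{remark}

\begin{remark}
For a CSS code, the $X$-type and $Z$-type parts of $B\otimes K$ are complementary isotropic subspaces, so $\beta=0$. This covers the X-cube model and Haah's cubic code. A code with $\beta\neq0$ therefore has no gapped interface with any CSS code.
\end{remark}

\section{Codes without gapped boundaries}\label{sec:examples}

\subsection{Examples for every prime}
Let
\[
f=1+x+x^{-1}+y+y^{-1}\,,
\]
and let $D$ be its zero set. The only nontrivial Minkowski decomposition of its Newton polygon is into two segments. A product of two binomials has at most four terms, so $f$ is absolutely irreducible. The curve $D$ is symmetric and non-toric. It is also primitive: a translation preserving $D$ fixes the constant term of $f$, and hence fixes every coefficient.

\begin{example}[Odd primes]
Take the code $L_{xf}$ of Example \ref{ex:realize}. It has one qudit per site and the generator
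\[
\big(1-z,\ (x-zx^{-1})f\big)\,.
\]
Its boundary form is $\la(x^{-1}-x)f\ra$. The only non-toric residue lies on $D$ and has rank one. For odd $p$, this code has no gapped boundary along $z=0$.
\end{example}

\begin{example}[Qubits]
Let $p=2$ and $a=1+xy+(xy)^{-1}$, and consider $L_{xf}\oplus L_{xfa}$. The zero set of $a$ is toric. So the only non-toric residue lies on $D$, where it has rank two and discriminant $a$.

Let $\zeta\in\IF_4$ be a primitive cube root of unity. At $(1,\zeta)$ we have
\[
f=a=0\,,\qquad \partial_xf=0\,,\qquad \partial_yf\neq0\,,\qquad \partial_xa=1\,.
\]
Thus $a$ has a simple zero at a smooth closed point of $D$. The involution preserves this closed point, so every norm $g\bar g$ has even valuation there. Hence $a$ is not a norm. By Proposition \ref{prop:explicit}, this code with two qubits per site has no gapped boundary along $z=0$.
\end{example}

\subsection{A cubic code with no gapped boundary in any direction}
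The next example belongs to the inversion-symmetric type of cubic codes studied by Kim \cite{Kim}. We denote the three translations by $x_1,x_2,x_3$.

\begin{proposition}
Let $p=13$. The code with one qudit per site and generator $(f,g)$, where
\begin{align*}
f&=(1+x_3)\big(1-x_1x_2+3(x_2-x_1)\big)\,,\\
g&=(1+x_2)\big(4(1-x_1x_3)+6(x_3-x_1)\big)\,,
\end{align*}
has no gapped boundary along any lattice plane.
\end{proposition}
\begin{proof}
Put $(a_1,a_2,a_3)=(1,2,5)$ and $w_i=(1-x_i)/(1+x_i)$. Then
\[
(f,g)=\prod_i(1+x_i)\cdot(a_2w_1-a_1w_2,\ a_3w_1-a_1w_3)\,.
\]
The polynomials are coprime, and the involution multiplies both by $-(x_1x_2x_3)^{-1}$. So Lemma \ref{lem:bezout} applies in any basis of $\IZ^3$.

The common zero set consists of three lines, on each of which two coordinates equal $-1$, and of the curve
\[
C:\quad x_i=\frac{t-a_i}{t+a_i}\,,
\]
which has multiplicity one. The involution acts on $C$ by $t\mapsto-t$. The six points $\pm a_i$ are distinct, so no nontrivial monomial is constant on $C$.

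Fix a plane and a period, and let $\Gamma\subset\IZ^3$ be the resulting lattice of rank two. Let $D'$ be the image of $C$ in $\Spec\IF_p[\Gamma]$. It is symmetric and non-toric. By Lemma \ref{lem:bezout}, the divisor of the Gram determinant over $\IF_p[\Gamma]$ is the pushforward of the intersection cycle of $f$ and $g$, including the components at $z=0$ and $z=\infty$. The involution exchanges the latter two sets of components, so they contribute an even multiplicity to $D'$. The three lines have toric or zero-dimensional images. Hence the residue on $D'$ has the parity of the degree of $C\to D'$. It suffices to show that this degree is odd for every $\Gamma$.

Work over $\overline{\IF}_p$. The inseparable degree is odd. By L\"uroth's theorem, the separable part is a map $\mathbb P^1\to\mathbb P^1$ of some degree $e$. Suppose that $e\geqslant2$.

The valuation of the monomial $x^\mu$ at $\pm a_i$ is $\pm\mu_i$, and it is zero at every other point. Points in the same fiber have valuations that are positive multiples of each other as functions on $\Gamma$. Let $n$ be a normal vector to $\Gamma$. If $n$ has no zero coordinate, all six points $\pm a_i$ are totally ramified. If it has two zero coordinates, four of them are. Both cases contradict the Riemann--Hurwitz bound $\sum_Q(e_Q-1)\leqslant2e-2$.

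So exactly one coordinate $n_l$ vanishes. Then $\pm a_l$ are totally ramified, and there is no other ramification. For the other two indices $i,j$, the fiber of $a_i$ is contained in $\{a_i,a_j\}$ or in $\{a_i,-a_j\}$. Thus $e=2$, and the deck transformation $t\mapsto a_l^2/t$ gives $a_ia_j=\pm a_l^2$. But modulo $13$ we have $2\neq\pm25$, $5\neq\pm4$ and $10\neq\pm1$. Hence $e=1$.

The boundary class is nonzero for every plane, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Relation with the classification of fracton phases}
The classification of three-dimensional stabilizer codes up to local circuits \cite{DSWC} is a finer problem than the one solved here, since all CSS codes lie in one interface class. Theorem \ref{thm:main} also assumes that the boundary terms commute and have some period. It makes no claim about non-commuting or aperiodic boundaries. Within these assumptions it is complete: it allows every code of prime qudit dimension, every period and arbitrary ancillas, and it shows that non-Pauli terms never gap a boundary that Pauli terms cannot.

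\end{document}
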